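\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Absence of gaps and local distribution of the spectral measure for quasi-periodic operators in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z^m$, $m\ge2$, with a weak analytic quasi-periodic potential having any number of frequencies. For most frequency matrices we prove the Bethe--Sommerfeld property: the spectrum is a single interval. We also bound the spectral measure from below at every energy and every phase, with the exponents of the free Laplacian. Its local dimension is $m/2$ at the two edges, is at most $1$ at every other point of the spectrum, and equals $1$ outside a set of Hausdorff dimension zero.
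\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The size of a finite Borel measure $\mu$ on $\R$ near a point $E$ is described by its lower and upper local dimensions,
\[
\underline D\mu(E)=\liminf_{\epsilon\to0}\frac{\ln\mu(E-\epsilon,E+\epsilon)}{\ln\epsilon},\qquad
\overline D\mu(E)=\limsup_{\epsilon\to0}\frac{\ln\mu(E-\epsilon,E+\epsilon)}{\ln\epsilon}.
\]
When they agree, their value $D\mu(E)$ is also known as the scaling index.

We study these quantities for the quasi-periodic Schr\"odinger operator
\begin{equation}\label{op}
(H_\theta u)(n)=\sum_{\|n'-n\|_1=1}u(n')+\lambda v(\theta+\alpha n)u(n),\qquad n\in\Z^m .
\end{equation}
Here $v$ is real analytic on $\T^d$, $\theta\in\T^d$, and the frequency $\alpha\in\T^{dm}$ is a $d\times m$ matrix. Let $\mu_\theta$ be the spectral measure of $\delta_0$. The spectral measure of $\delta_n$ is then $\mu_{\theta+\alpha n}$, and the density of states is $\nu=\int\mu_\theta\,d\theta$.

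Tang and Kohmoto \cite{TK} predicted that the scaling index in an absolutely continuous spectrum is $1$, apart from at most countably many singularities of van Hove type. In dimension $m=1$, Avila and Jitomirskaya \cite{AJ} proved $1/2$-H\"older continuity of absolutely continuous spectral measures. Li, You and Zhou \cite{LYZ} then computed both local dimensions, at every energy, for the subcritical almost Mathieu operator with Diophantine frequency. The upper one is $1/2$ at the edges of the gaps and $1$ on the rest of the spectrum. The lower one drops below $1$ exactly at the energies that are strongly resonant with the gaps.

In that picture all singularities come from the gaps, and the proofs rest on cocycles. For $m\ge2$ there is no cocycle, and the gaps are expected to disappear at weak coupling. This is the lattice, quasi-periodic form of the Bethe--Sommerfeld conjecture. Until it is settled, even the support of $\mu_\theta$ is unknown. We settle it for most frequencies, and then determine the local dimension outside a set of dimension zero.

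\subsection{Absence of gaps and local distribution at every energy}

\begin{theorem}\label{main1}
Let $m\ge2$, $d\ge1$, $v\in C^\omega(\T^d,\R)$ and $\delta>0$. There is $\lambda_0>0$ such that for each $0<\lambda<\lambda_0$ there is a set $\Omega\subset\T^{dm}$ of measure at least $1-\delta$ with the following property. For $\alpha\in\Omega$ there are $E_-<E_+$ such that, for every $\theta\in\T^d$:
\begin{enumerate}
\item The spectrum of $H_\theta$ is the interval $[E_-,E_+]$.
\item For every $E\in[E_-,E_+]$ and every $0<\epsilon\le1$,
\[
\mu_\theta(E-\epsilon,E+\epsilon)\ge c\,\epsilon\,\big(\epsilon+\dist(E,\{E_-,E_+\})\big)^{\frac m2-1}.
\]
\item At the edges this is sharp: $\mu_\theta(E_\pm-\epsilon,E_\pm+\epsilon)\le C\epsilon^{m/2}$.
\item For every $E\in[E_-,E_+]$, the equation $H_\theta u=Eu$ has a Bloch solution $u(n)=e^{2\pi i n\cdot x}U(\theta+\alpha n)$, where $x\in\T^m$, $U$ is analytic and $|U-1|\le1/2$.
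\end{enumerate}
The constants $c,C>0$ depend only on $m$, $d$ and $v$.
\end{theorem}

No genericity of $v$ is needed. The theorem applies, for instance, to the potential $2\lambda\cos2\pi(\theta+n\cdot\alpha)$ on $\Z^m$. For $m=1$ this is the almost Mathieu operator, which has Cantor spectrum.

Let us compare with earlier work. Small periodic potentials on $\Z^m$, $m\ge2$, open at most one gap, by Embree--Fillman \cite{EF} and Han--Jitomirskaya \cite{HJ}. The required smallness depends on the period, so this does not pass to quasi-periodic limits. Takase \cite{Ta} obtained an interval for sums of two weakly coupled almost Mathieu operators, where the variables separate. For \eqref{op} at weak coupling, Bourgain \cite{B2} constructed extended states and Kr\"uger \cite{Kr2} found some absolutely continuous spectrum. Both arguments discard a set of quasi-momenta, and neither excludes gaps. In the continuum, Karpeshina--Shterenberg \cite{KS} and Karpeshina--Parnovski--Shterenberg \cite{KPS} proved that there are no gaps at high energy. Theorem \ref{main1} covers the whole spectrum, including its edges. Without a smallness assumption, the spectrum can be a Cantor set in higher dimensions too \cite{HLQZ}.

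\subsection{Local dimension}

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}, let $\alpha\in\Omega$. There are a set $Z$ of Hausdorff dimension zero and a set $Z'$ of packing dimension zero, both independent of $\theta$, such that the following holds for $\mu=\mu_\theta$, $\theta\in\T^d$, and for $\mu=\nu$.
\begin{enumerate}
\item $\overline D\mu(E)\le1$ for every $E\in(E_-,E_+)$, with equality if $E\notin Z'$.
\item $D\mu(E)=1$ for every $E\in(E_-,E_+)\setminus Z$.
\item $D\mu(E_\pm)=m/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus the energies at which the scaling index exists and differs from $1$ form a set of packing dimension zero. We do not know whether this set is countable, as \cite{TK} would suggest. The set $\Omega$ depends on $\lambda$ and $v$, and our results say nothing about null sets of frequencies, such as diagonal matrices when $d=m$.
\end{remark}

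\subsection{Strongly coupled multi-frequency operators}

By Aubry duality we also obtain the following.

\begin{corollary}\label{cor}
Let $m\ge2$, $d\ge1$, and let $\Delta$ be the Laplacian on $\Z^d$. For every $\delta>0$ and all large $g$, there is a set of $(\alpha_1,\dots,\alpha_m)\in(\T^d)^m$ of measure at least $1-\delta$ for which
\[
\Delta+g\sum_{i=1}^m2\cos2\pi(x_i+k\cdot\alpha_i),\qquad k\in\Z^d,
\]
has an interval as its spectrum, for every $x\in\T^m$.
\end{corollary}

Interval spectrum for strongly coupled two-frequency operators on $\Z$ was proposed by Chulaevsky and Sinai \cite{CS}. Goldstein, Schlag and Voda \cite{GSV} proved it on $\Z$, for potentials satisfying non-degeneracy conditions on their level sets. To our knowledge, theirs is the result closest to Theorem \ref{main1}(1). Their conditions fail for $\cos2\pi x_1+\cos2\pi x_2$, whose zero set consists of straight lines. This function is the symbol of the Laplacian on $\Z^2$, up to a factor $2$.

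\subsection{Ideas of the proof}

We fix $E$ and follow a piece of the Fermi surface of the dual operator through all scales, deleting its resonant parts. Schemes of this kind appear in \cite{KS,KPS,GSV,Kr1}. A gap can open only if the whole piece becomes resonant. The difficulty is to exclude this for all $E$ at once.

Our one multi-scale input is the large deviation theorem of Jitomirskaya, Liu and Shi \cite{JLS}, which extends \cite{B2}. It places the resonant set near an algebraic hypersurface, but says nothing about the shape of that hypersurface. There are three further ingredients.
\begin{itemize}
\item A \emph{two-point dimension count} (Lemma \ref{dim}). Suppose that a translation moves two points of the Fermi surface, with different normals, onto the resonant hypersurface. This imposes two conditions, while the energy supplies only one parameter. So for most translations the resonant part of a curved surface is small, at every energy. We then remove frequencies as in Bourgain--Goldstein \cite{BG}.
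\item \emph{Symmetric critical points} (Lemma \ref{crit}). The Fermi surface shrinks to a point at the edges, and for $m=2$ it is flat at the centre of the band. Near these energies we first follow a critical point, which symmetry keeps fixed. We switch to the surface at the scale where its curvature becomes visible.
\item A \emph{wave packet} carried by the surviving surface bounds the Borel transform of $\mu_\theta$ from below, for every phase (Proposition \ref{low}). Since this holds on a whole interval of energies, Fatou's theorem takes the place of the dislocation argument of \cite{LYZ}.
\end{itemize}
The upper bound in Theorem \ref{main2} comes from the quantitative Sard theorem of Yomdin \cite{Yo}. The use of a positive ground state at the edges is classical; see \cite{Ko} for the quasi-periodic case.

\section{Preliminaries}

We write $\ee(t)=e^{2\pi it}$. Norms of vectors and distances on tori are taken in the maximum norm, and $|X|$ is the measure of a set $X$. After shifting the energy and rescaling $\lambda$, we may assume that
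\[
\hat v(0)=0,\qquad|\hat v(k)|\le e^{-\rho|k|}
\]
for some $\rho>0$. Positive constants denoted by $c,C$ depend only on $m,d,\rho$.

\subsection{Aubry duality}

For $k\in\Z^d$ write $k\alpha=\alpha^{T}k\in\T^m$, and let $\varphi(x)=\sum_{i=1}^m2\cos2\pi x_i$. The dual operator acts on $\ell^2(\Z^d)$ by
\[
(h(x)\psi)(k)=\varphi(x+k\alpha)\psi(k)+\lambda(S\psi)(k),\qquad S\psi=\hat v*\psi,\quad x\in\T^m .
\]
We write $h_W$ for its restriction to $W\subset\Z^d$. For a measurable family $\Psi=(\psi_x)_{x\in\T^m}$, set
\[
\tn\Psi=\sum_k\|\psi_\cdot(k)\|_{L^2(\T^m)},\qquad
(\mathcal U_\theta\Psi)(n)=\sum_k\ee\big(k\cdot(\theta+\alpha n)\big)\int\ee(n\cdot x)\psi_x(k)\,dx .
\]
If $\tn\Psi<\infty$, then Parseval's identity and a direct computation give, for every $\theta$,
\begin{equation}\label{dual}
\|\mathcal U_\theta\Psi\|_{\ell^2}\le\tn\Psi,\qquad H_\theta\,\mathcal U_\theta\Psi=\mathcal U_\theta(h\Psi).
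\end{equation}
The constant family $\psi_x=\delta_0$ is mapped to $\delta_0$.

\subsection{Large deviations}

Let $\Lambda(n)=[-n,n]^d\cap\Z^d$. Given $\rho_1>0$, call $\Lambda(n)$ \emph{$(x,E)$-good} if $G=(h_{\Lambda(n)}(x)-E)^{-1}$ exists and
\[
|G(a,b)|\le e^{\sqrt n}\quad\text{for all }a,b,\qquad|G(a,b)|\le e^{-\rho_1|a-b|}\quad\text{for }|a-b|\ge n/10 .
\]

\begin{theorem}[{\cite[Section 4 and Example 2]{JLS}}]\label{ldt}
There are $0<\gamma<1/2$ and $0<\rho_1\le\min(1,\rho/2)$, depending only on $m,d,\rho$, with the following property. For each $\delta>0$ there are $n_*$ and $\lambda_*>0$ such that, for $0<\lambda<\lambda_*$, there is a set $\Omega_0\subset\T^{dm}$ with $|\Omega_0|\ge1-\delta/2$ and
\[
|\{x\in\T^m:\Lambda(n)\text{ is not }(x,E)\text{-good}\}|\le e^{-n^\gamma}\qquad(\alpha\in\Omega_0,\ E\in\R,\ n\ge n_*).
\]
\end{theorem}

This is their estimate for the function $\varphi(x^1+\dots+x^d)$ on $(\T^m)^d$. The threshold $n_*$ does not depend on $\lambda$, because the initial scales are covered for every $\alpha$ by a Neumann series. Indeed, if $n$ is large and $\lambda\le e^{-n}$, the cube is good unless $|\varphi(x+k\alpha)-E|<2e^{-\sqrt n}$ for some $k\in\Lambda(n)$.

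\begin{lemma}\label{stab}
Let $n$ be large, let $\Lambda(n)$ be $(x',E')$-good, and let $|(x,E)-(x',E')|<e^{-4n}$. Then $G=(h_{\Lambda(n)}(x)-E)^{-1}$ exists, and
\[
|G(a,b)|\le e^{\rho_1n/4-\rho_1|a-b|},\qquad|(SG\delta_b)(j)|\le Ce^{-3\rho_1|j-b|/4}\quad\text{if }|j-b|>n .
\]
\end{lemma}

\begin{proof}
The Green's function at $(x',E')$ has norm at most $e^{2\sqrt n}$. By the resolvent identity, $G$ exists and differs from it by at most $e^{-3n}\le e^{-\rho_1|a-b|}$. This gives the first bound. The second follows by convolving with $\hat v$, since $\rho_1\le\rho/2$.
\end{proof}

\subsection{Semi-algebraic sets}

Embed each circle in $\R^2$ by $(\cos2\pi x,\sin2\pi x)$. A bounded subset of $\T^a\times\R^b$ has \emph{degree} at most $D\ge2$ if its image is defined by sign conditions on polynomials whose degrees add up to at most $D$. Addition on the torus and the relations $\dist\le r$ have bounded degree. We use the following facts, in which $C$ depends only on the ambient dimension and, in (S1), on the length of the formula.

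\begin{itemize}
\item[(S1)] A set defined from sets of degree at most $D$ by a first-order formula of bounded length has degree at most $D^C$ \cite[Chapter 14]{BPR}. Semi-algebraic maps do not raise dimension. The dimension of a set is at most that of its image plus the largest dimension of a fibre. The boundary of a semi-algebraic subset of $\T^a$ has dimension less than $a$.
\item[(S2)] A set of degree $D$ and dimension $l$ in a fixed bounded region is covered by at most $D^C$ maps from $(0,1)^l$ into the set, each of $C^1$ norm at most $C$. This is the Yomdin--Gromov lemma with polynomial bounds \cite[Theorem 1]{BN}.
\item[(S3)] If $X\subset\T^a$ has degree $D$ and dimension less than $a$, its $r$-neighbourhood has measure at most $D^Cr$, by (S2). Applying this to the boundary, a set of degree $D$ containing no ball of radius $r$ has measure at most $D^Cr$.
\item[(S4)] Let $X\subset[0,1]^{a+b}$ be semi-algebraic in the usual sense, of degree $D$ and measure at most $\eta$. Assume that $\ln D\ll\ln(1/\eta)$ and $\eta^{1/(a+b)}\le\zeta$. Then $X=X_1\cup X_2$, where the projection of $X_1$ to $[0,1]^a$ has measure at most $D^C\zeta$, and $X_2$ has the following property. If $\mathcal L$ is an affine $b$-plane with $|\mathrm{Proj}_{\mathcal L}e_j|<\zeta$ for $1\le j\le a$, then $X_2\cap\mathcal L$ has $b$-dimensional measure at most $D^C\zeta^{-1}\eta^{1/(a+b)}$. See \cite{B1,B2} and \cite[Lemma 2.3]{JLS}.
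\end{itemize}

\begin{lemma}\label{steep}
Let $X\subset\T^{dm}\times\T^m$ have degree at most $D$ and measure at most $\eta$, with $\eta$ small. Suppose that $1\le N\le N'$ and $(\ln DN')^2\le\ln(1/\eta)\le D$. Then
\[
|\{\alpha:(\alpha,k\alpha)\in X\text{ for some }k\text{ with }N\le|k|\le N'\}|\le D^C/N .
\]
\end{lemma}

\begin{proof}
Approximate the embedding of the torus within $\eta$ by a Taylor polynomial of degree $O(\ln(1/\eta))$ in the angles. Consider the angles whose approximate image lies within $\eta$ of $X$. They form a set that contains $X$ and is semi-algebraic in the angles, of degree at most $D^C$. By (S3) its measure is at most $D^C\eta$. Apply (S4) to this set with $\zeta=1/N$.

The part $X_1$ contributes at most $D^C/N$, for all $k$ together. For $X_2$, fix $k$, choose $i$ with $|k_i|=|k|$, and freeze all rows of $\alpha$ except the $i$-th. The points $(\alpha,k\alpha\bmod1)$ then lie on at most $(CN')^m$ affine $m$-planes of the kind allowed in (S4). Integrating over the frozen rows and summing over $k$ gives at most $(DN')^C\eta^{c}\le1/N$.
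\end{proof}

\section{Estimates for the Schur complement}

We use three parameters, chosen in this order. The integer $K\ge\max(3,2/\gamma)$ depends only on $m,d,\rho$ and is fixed in Proposition \ref{elim}. The integer $L_0\ge n_*$ is large, depending on $K$ and $\delta$. Finally, $\lambda_0\le\lambda_*$ is small, depending on $L_0$. Put
\[
L_s=L_0^{K^s},\qquad r_s=e^{-5L_s},\qquad w_s=e^{-L_s^\gamma/(4m)},\qquad\e_s=e^{-L_{s+1}^2}.
\]
Let $N_0=0$, let $N_s=L_{s+3}$ for $s\ge1$, and let $\Lambda_s=\Lambda(N_s)$. For $s\ge1$ we have
\begin{equation}\label{hier}
\e_{s-1}\ll r_s\ll w_s\ll r_{s-1}\ll1/N_s ,
\end{equation}
where $a\ll b$ means that $a$ is below any prescribed power of $b$ once $L_0$ is large.

The sites treated at stage $s$ are
\[
A_1=\{0<|k|\le N_1\},\qquad A_s=\{N_{s-1}/2<|k|\le N_s\}\quad(s\ge2).
\]
For $n\in\{L_{s-1},L_s\}$ define the resonant sets
\begin{align*}
B_{1,n}(E)&=\{x:|\varphi(x)-E|<e^{-n}\},\\
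B_{s,n}(E)&=\{x:\Lambda(n)\text{ is not }(x,E)\text{-good}\}\qquad(s\ge2).
\end{align*}
For $\alpha\in\Omega_0$ each of them has measure at most $e^{-n^\gamma}$, and so contains no ball of radius $e^{-n^\gamma/m}$. Hence
\begin{equation}\label{bdry}
\dist(x,\partial B_{s,n}(E))\le e^{-n^\gamma/m}\qquad\text{for all }x\in B_{s,n}(E).
\end{equation}

\begin{definition}
A point $(x,E)$ \emph{passes stage $s$} if there are $n\in\{L_{s-1},L_s\}$ and $(x',E')$ with $|(x,E)-(x',E')|<e^{-4n}$ such that $x'+k\alpha\notin B_{s,n}(E')$ for all $k\in A_s$. It is \emph{$s$-regular} if it passes stages $1,\dots,s$. Every point is $0$-regular.
\end{definition}

The $s$-regular points form an open set. Let $\Lambda_s'=\Lambda_s\setminus\{0\}$. Wherever $G_s=(h_{\Lambda_s'}(x)-E)^{-1}$ exists, define
\[
\psi_s=\delta_0-\lambda G_s1_{\Lambda'_s}S\delta_0,\qquad
f_s(x,E)=\frac{\det(h_{\Lambda_s}(x)-E)}{\det(h_{\Lambda_s'}(x)-E)} .
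\]
In particular $\psi_0=\delta_0$ and $f_0=\varphi(x)-E$. By Schur's formula,
\begin{equation}\label{schur}
(h(x)-E)\psi_s=f_s\delta_0+\xi_s,\qquad f_s=f_0+\lambda(S\psi_s)(0),\qquad\xi_s=\lambda1_{\Lambda_s^c}S\psi_s .
\end{equation}
The function $f_s$ is real. The reflection $k\mapsto-k$ conjugates $h(-x)$ to the transpose of $h(x)$, so
\begin{equation}\label{even}
f_s(-x,E)=f_s(x,E).
\end{equation}

Let $\|\psi\|_t=\sum_k|\psi(k)|e^{t|k|}$ and $\sigma=\rho_1/32$. Below, $\partial$ stands for any partial derivative in $(x,E)$ of order $0$, $1$ or $2$.

\begin{lemma}\label{reg}
Let $s\ge1$. At every $s$-regular point, $G_s$ exists and
\begin{align}
\|\partial(\psi_s-\delta_0)\|_{2\sigma}+|\partial(f_s-f_0)|&\le\e_1,\label{r1}\\
\|\xi_s\|_\sigma&\le\e_{s+1},\label{r2}\\
\|\psi_s-\psi_{s-1}\|_0+|\partial(f_s-f_{s-1})|&\le\e_s.\label{r3}
\end{align}
\end{lemma}

\begin{proof}
Let $n_j$ be the size with which the point passes stage $j$. To each $k\in\Lambda_s'$ we attach a set $W_k\subset\Lambda_s'$ containing $k$, as follows.
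\begin{itemize}
\item If $s=1$ or $|k|\le N_1/2$, let $W_k=\{k\}$.
\item If $N_{j-1}/2<|k|\le N_j/2$ with $2\le j<s$, let $W_k=k+\Lambda(n_j)$.
\item If $s\ge2$ and $|k|>N_{s-1}/2$, truncate each coordinate of $k$ to $[-N_s+n_s,N_s-n_s]$. This gives a point $k'\in A_s$, and we let $W_k=k'+\Lambda(n_s)$.
\end{itemize}
If $W_k$ is a cube of size $n$, then Lemma \ref{stab} applies to it, and all points of $\Lambda_s\setminus W_k$ are at distance more than $n$ from $k$. If $W_k=\{k\}$, then $|\varphi(x+k\alpha)-E|\ge e^{-L_1}/2$.

Let $u_k=(h_{W_k}-E)^{-1}\delta_k$, and write $(h_{\Lambda_s'}-E)u_k=\delta_k+q_k$. Then $q_k=\lambda1_{\Lambda_s'\setminus W_k}Su_k$, so that
\[
\sum_j|q_k(j)|e^{\rho_1|j-k|/2}\le C\lambda e^{L_1}\le\tfrac12 .
\]
Moreover $\sum_j|u_k(j)|e^{\rho_1|j-k|/2}$ is at most $2e^{L_1}$ for a single site and at most $e^n$ for a cube of size $n$.

Let $V$ and $R$ be the matrices with columns $u_k$ and $q_k$. Then $(h_{\Lambda'_s}-E)V=1+R$, and $R$ has norm at most $1/2$ in $\|\cdot\|_t$ for $0\le t\le\rho_1/2$. Thus $G_s=V(1+R)^{-1}$ exists. The size of any cube $W_k$ is at most $\rho_1|k|/16$, and therefore
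\[
\|G_s\psi\|_{t/2}\le4e^{L_1}\|\psi\|_t\quad(\rho_1/8\le t\le\rho_1/2),\qquad\|G_s\psi\|_0\le4e^{L_s}\|\psi\|_0 .
\]

Each $\partial G_s$ is a sum of products of at most three factors $G_s$ and of bounded diagonal matrices. Starting from $\|S\delta_0\|_{\rho_1/2}\le C$, we get $\|\partial(\psi_s-\delta_0)\|_{2\sigma}\le C\lambda e^{3L_1}$. With \eqref{schur}, this proves \eqref{r1} for small $\lambda$. It also gives $\|\partial\xi_s\|_\sigma\le Ce^{-\sigma N_s}$, which proves \eqref{r2}.

For $s=1$, \eqref{r3} follows from \eqref{r1}. For $s\ge2$ we have $\psi_s-\psi_{s-1}=-G_s1_{\Lambda_s}\xi_{s-1}$. Hence $\|\partial(\psi_s-\psi_{s-1})\|_0\le Ce^{3L_s-\sigma L_{s+2}}$. Since $K\ge3$, \eqref{r3} follows from \eqref{schur}.
\end{proof}

\begin{corollary}\label{bloch}
Suppose that $(x,E)$ is $s$-regular for all $s$ and that $f_s(x,E)\to0$. Then for every $\theta$ the equation $H_\theta u=Eu$ has a solution $u(n)=\ee(n\cdot x)U(\theta+\alpha n)$, with $U$ analytic and $|U-1|\le\e_1$.
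\end{corollary}

\begin{proof}
By Lemma \ref{reg}, $\psi_s$ converges in $\ell^1$ to some $\psi$ with $h(x)\psi=E\psi$ and $\|\psi-\delta_0\|_{2\sigma}\le\e_1$. Take $U(\theta)=\sum_k\psi(k)\ee(k\cdot\theta)$.
\end{proof}

\section{Elimination of frequencies}

Fix $s\ge1$ and put $s'=\max(s-2,0)$. At stage $s$ we describe the Fermi surface by $F=f_{s'}$. This function approximates $f_{s-1}$ very well, while for $s\ge2$ its degree is much smaller than $|k|$ for all $k\in A_s$.

Let $\mathcal W_s(\alpha)$ be the set of $(x,x',\tau,E)\in(\T^m)^3\times[-2m-1,2m+1]$ such that
\begin{itemize}
\item $F$ is defined and vanishes at $(x,E)$ and at $(x',E)$;
\item $\nabla_xF(x,E)$ and $\nabla_xF(x',E)$ are linearly independent;
\item $x+\tau$ and $x'+\tau$ belong to $\partial B_{s,L_s}(E)$.
\end{itemize}
Let $\pi_i:\T^m\to\T^{m-1}$ delete the $i$-th coordinate, and set
\[
\mathcal X_{s,i}(\alpha)=\{(\pi_ix,\pi_ix',\tau):(x,x',\tau,E)\in\mathcal W_s(\alpha)\}\subset\T^{3m-2}.
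\]

\begin{lemma}\label{dim}
For every $\alpha$, the set $\mathcal X_{s,i}(\alpha)$ has dimension at most $3m-3$.
\end{lemma}

\begin{proof}
Map $\mathcal W_s(\alpha)$ to $(b,b',E)=(x+\tau,x'+\tau,E)$. The image has dimension at most $2(m-1)+1$. A fibre consists of those $\tau$ that solve $F(b-\tau,E)=F(b'-\tau,E)=0$ with independent gradients, so it has dimension at most $m-2$. Now use (S1).
\end{proof}

Let $\mathcal C$ consist of the points $x^+=(0,\dots,0)$ and $x^-=(\frac12,\dots,\frac12)$, together with $x^0=(0,\frac12)$ when $m=2$.

\begin{proposition}\label{elim}
If $K$ is large enough, then for every $s\ge1$ the following holds for all $\alpha$ outside a set of measure at most $1/L_s$, and for all $k\in A_s$.
\begin{enumerate}
\item For $1\le i\le m$,
\[
\big|\{(y,y'):\dist\big((y,y',k\alpha),\mathcal X_{s,i}(\alpha)\big)\le w_s^2\}\big|\le w_s^{1/(3m)} .
\]
\item If $x_*\in\mathcal C$ and $E$ is an eigenvalue of $h_{\Lambda_{s'}}(x_*)$, then
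\[
\dist\big(x_*+k\alpha,\partial B_{s,L_{s-1}}(E)\big)>e^{-L_{s-1}^\gamma/m}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $w=w_s$, and let $P$ denote bounds of the form $L_{s+1}^C$, with $C$ independent of $K$. By Cramer's rule and (S1), all the sets below have degree at most $P$, jointly in $\alpha$ and the other variables.

Let $Y(\alpha,\tau)$ be the set in (1) with $\tau$ in place of $k\alpha$. By Lemma \ref{dim} and (S3), $\int|Y(\alpha,\tau)|\,d\tau\le Pw^2$. Let $X$ be the set of $(\alpha,\tau)$ for which $Y(\alpha,\tau)$ contains a ball of radius $w^{1/(2m)}$, for some $i$. Such a ball has measure at least $w$, so $|X|\le Pw$. If $(\alpha,\tau)\notin X$, then (S3) gives $|Y(\alpha,\tau)|\le Pw^{1/(2m)}\le w^{1/(3m)}$.

Let $X'$ be the set of $(\alpha,\tau)$ for which (2) fails with $\tau$ in place of $k\alpha$. For each $\alpha$ there are at most $P$ eigenvalues, so (S3) gives $|X'|\le Pe^{-L_{s-1}^\gamma/m}$.

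We remove those $\alpha$ for which $(\alpha,k\alpha)\in X\cup X'$ for some $k\in A_s$. If $s=1$, the sets $X,X'$ do not depend on $\alpha$, and $k\alpha$ is uniformly distributed for each $k\neq0$. The removed measure is then at most $(2N_1+1)^d|X\cup X'|\le1/L_1$. If $s\ge2$, apply Lemma \ref{steep} with $N=L_{s+2}/2$, $N'=L_{s+3}$ and $\eta=\exp(-L_{s-1}^\gamma/(2m))$. The removed measure is at most $L_{s+1}^{C}/L_{s+2}$, which is below $1/L_s$ when $K\ge C+1$.
\end{proof}

Let $\Omega$ be the set of $\alpha\in\Omega_0$ for which Proposition \ref{elim} holds at every stage. Then $|\Omega|\ge1-\delta$ for large $L_0$. From now on $\alpha\in\Omega$ is fixed.

\section{Lower bound for the spectral measure}

\subsection{The critical points}

\begin{lemma}\label{crit}
For each $x_*\in\mathcal C$ there is $E_*$ with the following properties. For every $s\ge1$, all points within $r_{s-1}$ of $(x_*,E_*)$ are $s$-regular. For every $s\ge0$, $|f_s(x_*,E_*)|\le4\e_{s+1}$.
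\end{lemma}

\begin{proof}
Put $a_0=\varphi(x_*)$. We construct $a_s$, $s\ge1$, such that $f_s(x_*,a_s)=0$, $|a_s-a_{s-1}|\le2\e_s$, and all points within $2r_{s-1}$ of $(x_*,a_s)$ are $s$-regular.

Suppose that $a_0,\dots,a_{s-1}$ have been found. The number $a_{s'}$ is an eigenvalue of $h_{\Lambda_{s'}}(x_*)$. By Proposition \ref{elim}(2) and \eqref{bdry}, we have $x_*+k\alpha\notin B_{s,L_{s-1}}(a_{s'})$ for all $k\in A_s$. So all points within $e^{-4L_{s-1}}$ of $(x_*,a_{s'})$ pass stage $s$. Since $|a_{s-1}-a_{s'}|\le2\e_{s-1}$, all points within $3r_{s-1}$ of $(x_*,a_{s-1})$ are $s$-regular. On that ball $|\partial_Ef_s+1|\le\e_1$, and $|f_s(x_*,a_{s-1})|\le\e_s$ by \eqref{r3}. This produces $a_s$.

Let $E_*=\lim a_s$. Then $|E_*-a_s|\le3\e_{s+1}$, and both claims follow.
\end{proof}

We write $E_+$, $E_-$ and $E_0$ for the energies attached to $x^+$, $x^-$ and $x^0$. They lie within $4\e_1$ of $2m$, $-2m$ and $0$. In the rest of this section we fix
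\[
E\in(E_-,E_+),\qquad\text{with }E\ne E_0\text{ if }m=2 .
\]

\subsection{The initial piece of the Fermi surface}

After relabelling coordinates, we write $x=(y,t)\in\R^{m-1}\times\R$. Subscripts $1$ and $t$ denote derivatives in $y_1$ and $t$. Put
\[
\kappa(F)=F_{11}F_t^2-2F_{1t}F_1F_t+F_{tt}F_1^2 .
\]
If $F$ vanishes on the graph $t=\chi(y)$ and $F_t\neq0$, then $\chi_{11}=-\kappa(F)/F_t^3$.

\begin{lemma}\label{start}
There are $s_0\ge0$, a number $\varrho\in[r_{s_0}/2,1]$, a labelling of the coordinates, and a closed box $O=Y\times I$ with these properties.
\begin{enumerate}
\item $Y$ is a cube of side at least $c\varrho$, and $\varrho^{m-2}\ge c\dist(E,\{E_-,E_+\})^{\frac m2-1}$.
\item For $x\in O$, the point $(x,E)$ is $s_0$-regular, and $F=f_{s_0}(\cdot,E)$ satisfies
\begin{equation}\label{nd}
|F_t|\ge c\varrho,\qquad|\nabla F|\le C\varrho,\qquad|\kappa(F)|\ge c\varrho^2 .
\end{equation}
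\item $F$ vanishes on a continuous graph over $Y$ that stays at distance at least $c\varrho$ from the ends of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a $C^2$ function $q$ vanishes at a point where $q_t\ne0$ and $\kappa(q)\ne0$. By continuity, there is a box around that point on which every function sufficiently $C^2$-close to $q$ satisfies \eqref{nd} and (3) with $\varrho=1$. The constants depend on $q$. We use this observation twice. Let $\varrho_0=\varrho_0(m)$ be a small constant.

\smallskip
\textbf{Case 1: $|E-E_*|<\varrho_0^2$ for some $x_*\in\mathcal C$.} Let $\varrho=|E-E_*|^{1/2}$, and let $s_0\ge0$ be minimal with $r_{s_0}\le2\varrho$. By Lemma \ref{crit}, all points within $2\varrho$ of $(x_*,E_*)$ are $s_0$-regular. Consider
\[
\tilde F(z)=\varrho^{-2}f_{s_0}(x_*+\varrho z,E),\qquad|z|\le1 .
\]
Let $\varsigma=\operatorname{sgn}(E-E_*)$ and $\varsigma_i=-\cos2\pi x_{*,i}\in\{\pm1\}$. Since $-x_*=x_*$ on the torus, \eqref{even} gives $\nabla\tilde F(0)=0$. By \eqref{r1} and Lemma \ref{crit},
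\[
\tilde F(0)=-\varsigma+O(\e_1+\e_{s_0+1}r_{s_0}^{-2}),\qquad\nabla^2\tilde F=8\pi^2\operatorname{diag}(\varsigma_i)+O(\varrho_0+\e_1).
\]
Hence $\tilde F$ is as close as we wish in $C^2$ to $q(z)=-\varsigma+4\pi^2\sum_i\varsigma_iz_i^2$.

Some $\varsigma_i$ equals $\varsigma$. For $x^\pm$ this is because $E_-<E<E_+$, and for $x^0$ both signs occur. Take that coordinate as $t$. At $y=0$, $t=1/(2\pi)$ we have $q=0$, $q_t\ne0$ and $\kappa(q)=q_{11}q_t^2\ne0$. Only finitely many $q$ occur, and this fixes $\varrho_0$. Scaling back gives the lemma.

\smallskip
\textbf{Case 2: all other $E$.} Take $s_0=0$ and $\varrho=1$. The energy lies in a compact subset of $(-2m,2m)$ that depends only on $m$ and omits $0$ when $m=2$. For each energy in this set we can choose $x_3,\dots,x_m$ so that
\[
E'=E-\sum_{i\ge3}2\cos2\pi x_i\in(-4,4)\setminus\{0\}.
\]
Put $x_1=0$ if $E'>0$ and $x_1=1/2$ if $E'<0$. Then $\varphi(x)=E$ has a solution with $\sin2\pi x_2\ne0$. With $t=x_2$ we get $\varphi_t\ne0$ and $\kappa(\varphi)=\varphi_{11}\varphi_t^2\ne0$. Compactness makes the constants uniform.
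\end{proof}

By \eqref{r3} and \eqref{hier}, the bounds \eqref{nd} persist, with constants changed once by a factor $2$. More precisely, if $x\in O$ and $(x,E)$ is $s$-regular with $s\ge s_0$, then \eqref{nd} holds at $x$ for every $F=f_j(\cdot,E)$ with $\max(s_0-1,0)\le j\le s$.

\subsection{The induction}

Subdivide $Y$ dyadically. For $s\ge s_0$, the closed dyadic cubes with side in $(r_s^3/2,r_s^3]$ form \emph{generation $s$}. Such a cube $Q$ is \emph{alive} if there is a continuous function $\chi_Q$ on $Q$ such that $f_s(y,\chi_Q(y),E)=0$ and the tube
\[
T_Q=\{(y,t):y\in Q,\ |t-\chi_Q(y)|\le r_s^2\}
\]
lies in $O$ and consists of points $x$ with $(x,E)$ $s$-regular. By Lemma \ref{start}, all cubes of generation $s_0$ are alive.

\begin{proposition}\label{ind}
Let $s>s_0$ and let $Q$ be an alive cube of generation $s-1$. Then the alive cubes $Q'\subset Q$ of generation $s$ with $T_{Q'}\subset T_Q$ have total measure at least $(1-2^{-s-1})|Q|$.
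\end{proposition}

\begin{proof}
Write $\chi=\chi_Q$, $w=w_s$ and $B=B_{s,L_s}(E)$, and note that $\varrho\ge r_{s-1}/2$. For $k\in A_s$ let
\[
Q_k=\{y\in Q:(y,\chi(y))+k\alpha\in B\}.
\]

\textbf{Step 1: $|Q_k|^2\le2w^{1/(3m)}$.} On $T_Q$, the function $F=f_{s'}(\cdot,E)$ differs from $f_{s-1}(\cdot,E)$ by at most $\e_{s-1}$. By \eqref{nd} and \eqref{hier}, it vanishes on a smooth graph $t=\tilde\chi(y)$ in $T_Q$, and
\[
|\tilde\chi-\chi|\le w^4,\qquad|\nabla\tilde\chi|\le C,\qquad|\nabla^2\tilde\chi|\le C/\varrho,\qquad|\tilde\chi_{11}|\ge c .
\]
Discard the pairs $(y,y')\in Q\times Q$ such that $y$ or $y'$ is within $w$ of $\partial Q$, or such that $|\tilde\chi_1(y)-\tilde\chi_1(y')|<w$. Since $|\tilde\chi_{11}|\ge c$, these pairs have measure at most $Cw$.

Let $(y,y')\in Q_k\times Q_k$ be a remaining pair. By \eqref{bdry}, there are points $z=(a,b)$ and $z'=(a',b')$, within $w^4$ of $(y,\chi(y))$ and $(y',\chi(y'))$ respectively, such that $z+k\alpha$ and $z'+k\alpha$ lie in $\partial B$. For $|p|\le w^2$ put
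\[
\Phi(p)=\big(\tilde\chi(a+pe_1)-b\big)-\big(\tilde\chi(a'+pe_1)-b'\big).
\]
Then $|\Phi(0)|\le Cw^4$ and $|\Phi'|\ge w-Cw^2/\varrho\ge w/2$. So $\Phi(p)=0$ for some $|p|\le Cw^3$.

Set $\zeta=(pe_1,\tilde\chi(a+pe_1)-b)$, so that $|\zeta|\le Cw^3$. Both $z+\zeta$ and $z'+\zeta$ lie on the graph of $\tilde\chi$. The gradients of $F$ at these points are independent, because $\Phi'(p)\ne0$. Therefore
\[
(z+\zeta,\ z'+\zeta,\ k\alpha-\zeta,\ E)\in\mathcal W_s(\alpha).
\]
It follows that $(y,y',k\alpha)$ is within $w^2$ of $\mathcal X_{s,i}(\alpha)$, where $i$ is the index of the coordinate $t$. By Proposition \ref{elim}(1), $|Q_k|^2\le w^{1/(3m)}+Cw$, as claimed.

\smallskip
\textbf{Step 2: the next generation.} By Step 1 and \eqref{hier},
\[
\Big|\bigcup_{k\in A_s}Q_k\Big|\le2(2N_s+1)^dw^{1/(6m)}\le2^{-s-1}|Q| .
\]
Let $Q'\subset Q$ be a cube of generation $s$ containing a point $y_0$ outside this union. Every $(y,t)$ with $y\in Q'$ and $|t-\chi(y)|\le2r_s^2$ lies in $T_Q$, and its distance from $(y_0,\chi(y_0))$ is less than $e^{-4L_s}$. So it passes stage $s$ and is $s$-regular.

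By \eqref{r3}, $|f_s(y,\chi(y),E)|\le\e_s$ on $Q'$. By \eqref{nd}, $f_s(\cdot,E)$ vanishes on a continuous graph over $Q'$ within $C\e_s/\varrho\le r_s^2$ of $\chi$. Thus $Q'$ is alive and $T_{Q'}\subset T_Q$. The remaining cubes of generation $s$ in $Q$ are contained in $\bigcup_kQ_k$.
\end{proof}

Consequently, the alive cubes of each generation have total measure at least $|Y|/2\ge c\varrho^{m-1}$.

\subsection{The Borel transform}

Let $M_\theta(z)=\int(E'-z)^{-1}d\mu_\theta(E')$.

\begin{proposition}\label{low}
For every $\theta$ and every $s>s_0$,
\[
\operatorname{Im}M_\theta(E+i\e_{s+1})\ge c\dist(E,\{E_-,E_+\})^{\frac m2-1}.
\]
\end{proposition}

\begin{proof}
Let $\epsilon=\e_{s+1}$. Let $X$ be the union, over the alive cubes $Q$ of generation $s$, of the sets
\[
\{(y,t):y\in Q,\ |t-\chi_Q(y)|\le\epsilon/\varrho\}\subset T_Q .
\]
Then $|X|\ge c\varrho^{m-2}\epsilon$, and $|f_s(\cdot,E)|\le C\epsilon$ on $X$ by \eqref{nd}.

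Put $u=\mathcal U_\theta(1_X\psi_s)$. By \eqref{schur}, \eqref{r1} and \eqref{r2}, for $x\in X$ we have
\[
\big|\big((h(x)-E-i\epsilon)\psi_s\big)(k)\big|\le C\epsilon e^{-\sigma|k|}.
\]
So \eqref{dual} gives $\|(H_\theta-E-i\epsilon)u\|\le C\epsilon|X|^{1/2}$. On the other hand, $|u(0)|\ge|X|/2$ by \eqref{r1}. The Cauchy--Schwarz inequality now yields
\[
\frac{|X|^2}4\le\|(H_\theta-E+i\epsilon)^{-1}\delta_0\|^2\,\|(H_\theta-E-i\epsilon)u\|^2\le C\epsilon|X|\operatorname{Im}M_\theta(E+i\epsilon).
\]
Thus $\operatorname{Im}M_\theta(E+i\epsilon)\ge c\varrho^{m-2}$, and Lemma \ref{start}(1) finishes the proof.
\end{proof}

\section{Upper bound for the spectral measure}

This section uses only the assumption $\alpha\in\Omega_0$.

\begin{proposition}\label{up}
Let $0<\beta<1$. For every large $j$ there is a set $Z_{\beta,j}$, a union of at most $j^C$ intervals of length at most $C2^{-\beta j}$, such that with $\epsilon=2^{-j}$,
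\[
\mu_\theta(E-\epsilon,E+\epsilon)\le j^C\epsilon^{1-\beta}\qquad\text{for all }E\notin Z_{\beta,j}\text{ and all }\theta .
\]
\end{proposition}

\begin{proof}
Let $\Lambda=\Lambda(\lceil j^{2/\gamma}\rceil)$, and let $P$ denote bounds of the form $j^C$. Add to $h_\Lambda(x)$ a constant real diagonal matrix of norm at most $\epsilon$, chosen so that the sum has simple spectrum at $x=0$. Let $p(x,E)$ be the characteristic polynomial of the sum, and let $E_l(x)$ be its ordered eigenvalues. The discriminant is a nonzero trigonometric polynomial, so the eigenvalues are simple for almost every $x$.

\smallskip
\textbf{Step 1: near-critical values.} The set
\[
\{(x,E):p=0,\ \partial_Ep\ne0,\ |\nabla_xp|\le\epsilon^\beta|\partial_Ep|\}
\]
has degree at most $P$. Along a $C^1$ curve in it we have $|dE|\le C\epsilon^\beta|dx|$. By (S2), its projection to the energy axis is covered by $P$ intervals of length $C\epsilon^\beta$. Let $Z_{\beta,j}$ be the closed $\epsilon^\beta$-neighbourhood of these intervals.

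\smallskip
\textbf{Step 2: a Wegner estimate.} Let $E\notin Z_{\beta,j}$ and $t\le\epsilon^\beta$. For almost every $x$, each eigenvalue within $t$ of $E$ satisfies $|\nabla E_l(x)|>\epsilon^\beta$. Hence
\[
|\{x:\min_l|E_l(x)-E|\le t\}|\le\epsilon^{-\beta}\sum_{i,l}\int_{\{|E_l-E|\le t\}}|\partial_iE_l|\,dx\le P\epsilon^{-\beta}t .
\]
The last inequality is the area formula on lines in direction $i$. Indeed, $p(\cdot,E')$ restricts on such a line to a nonzero trigonometric polynomial of degree $\#\Lambda$, which has at most $2\#\Lambda$ zeros. For $t>\epsilon^\beta$ the resulting bound is trivial. So the distance $q(x)$ from $E$ to the spectrum of $h_\Lambda(x)$ satisfies
\begin{equation}\label{weg}
|\{x:q(x)\le t\}|\le P\epsilon^{-\beta}t\qquad(t\ge\epsilon).
\end{equation}

\textbf{Step 3: duality.} Let $X$ be the set of $x$ such that $q(x)>\epsilon$ and $\Lambda$ is $(x,E)$-good. By \eqref{weg} and Theorem \ref{ldt},
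\[
|X^c|\le P\epsilon^{1-\beta},\qquad\int_Xq^{-2}\,dx\le P\epsilon^{-1-\beta}.
\]
For $x\in X$ let $u_x=(h_\Lambda(x)-E)^{-1}\delta_0$, and write $(h(x)-E)u_x=\delta_0+\xi_x$. Since $\|u_x\|_{\ell^2}\le1/q(x)$, we have $\tn{1_Xu}^2\le P\epsilon^{-1-\beta}$. By Lemma \ref{stab}, $\tn{1_X\xi}\le\epsilon$. Now \eqref{dual} gives
\[
\delta_0=\mathcal U_\theta(1_{X^c}\delta_0)+(H_\theta-E)\,\mathcal U_\theta(1_Xu)-\mathcal U_\theta(1_X\xi).
\]
Apply the spectral projection of $H_\theta$ onto $(E-\epsilon,E+\epsilon)$ and take norms. We obtain
\[
\mu_\theta(E-\epsilon,E+\epsilon)^{1/2}\le|X^c|^{1/2}+\epsilon\tn{1_Xu}+\epsilon\le(P\epsilon^{1-\beta})^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{main1}}

\textit{Part (2).} By Fatou's theorem, for almost every $E$ the function $\pi^{-1}\operatorname{Im}M_\theta(E+i\epsilon)$ converges, as $\epsilon\to0$, to the density of the absolutely continuous part of $\mu_\theta$. Proposition \ref{low} applies to all $E\in(E_-,E_+)$ with at most one exception. So the density is at least $c\dist(E,\{E_-,E_+\})^{m/2-1}$ almost everywhere on $[E_-,E_+]$. Integration gives (2). In particular, $[E_-,E_+]$ is contained in the spectrum.

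\smallskip
\textit{Part (4).} For $E_\pm$ and $E_0$, use Lemma \ref{crit} and Corollary \ref{bloch}. For any other $E\in(E_-,E_+)$, Proposition \ref{ind} gives a nested sequence of compact tubes, one from each generation. Let $x$ be a common point. Then $(x,E)$ is $s$-regular for all $s$, and $|f_s(x,E)|\le Cr_s^2$ for $s\ge s_0$. Corollary \ref{bloch} applies again.

\smallskip
\textit{Parts (1) and (3).} At $E_+$ the quasi-momentum is $x^+=0$. The real part of the Bloch solution is therefore a solution $u$ of $H_\theta u=E_+u$ with $1/2\le u\le2$. For $g\in\ell^2(\Z^m)$ this gives the ground state identity
\[
\langle g,(E_+-H_\theta)g\rangle=\sum_{\text{edges }\{n,n'\}}u(n)u(n')\Big|\frac{g(n)}{u(n)}-\frac{g(n')}{u(n')}\Big|^2\ge0 .
\]
Hence there is no spectrum above $E_+$.

Let $g_t=e^{-t(E_+-H_\theta)}\delta_0$. Then $g_t\ge0$ and $\sum_ng_t(n)u(n)=u(0)$, so $\|g_t\|_{\ell^1}\le4$. We use the Nash inequality \cite{Na} on $\Z^m$,
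\[
\|g\|_{\ell^2}^{2+4/m}\le C\|\nabla g\|_{\ell^2}^2\|g\|_{\ell^1}^{4/m}.
\]
Applied to $g_t/u$, it gives $\frac d{dt}\|g_t\|_{\ell^2}^2\le-c\|g_t\|_{\ell^2}^{2+4/m}$. So $\|g_t\|_{\ell^2}^2\le Ct^{-m/2}$, and
\[
\mu_\theta(E_+-\epsilon,E_++\epsilon)\le e^2\|g_{1/\epsilon}\|_{\ell^2}^2\le C\epsilon^{m/2}.
\]

At $E_-$, conjugate by $(-1)^{n_1+\dots+n_m}$. This turns $-H_\theta$ into the operator \eqref{op} with potential $-v$, and turns the real part of the Bloch solution at $x^-$ into a positive solution. The same argument then applies. \qed

\subsection{Proof of Theorem \ref{main2}}

All our bounds are uniform in $\theta$, so they hold for $\nu$ as well. Theorem \ref{main1}(2) gives $\overline D\mu\le1$ on $(E_-,E_+)$. Together with Theorem \ref{main1}(3) it gives $D\mu(E_\pm)=m/2$. Put
\[
Z=\bigcup_{l\ge2}\ \limsup_{j\to\infty}Z_{1/l,j},\qquad Z'=\bigcup_{l\ge2}\ \liminf_{j\to\infty}Z_{1/l,j}.
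\]
For all $a,\beta>0$ the series $\sum_jj^C2^{-a\beta j}$ converges, so $Z$ has Hausdorff dimension zero. Each set $\bigcap_{j\ge J}Z_{\beta,j}$ has upper box dimension zero, so $Z'$ has packing dimension zero.

If $E\notin Z$, Proposition \ref{up} applies for each $\beta=1/l$ and all large $j$. Hence $\underline D\mu(E)\ge1$. If $E\notin Z'$, it applies for each $\beta=1/l$ and infinitely many $j$. Hence $\overline D\mu(E)\ge1$. \qed

\subsection{Proof of Corollary \ref{cor}}

Take $v(\theta)=\sum_{l=1}^d2\cos2\pi\theta_l$ and $\lambda=1/g$, and let $\alpha_1,\dots,\alpha_m$ be the columns of $\alpha$. The operator in the corollary is then $g\,h(x)$. The map $\Psi\mapsto(\mathcal U_\theta\Psi)_\theta$ extends to a unitary map that intertwines the direct integrals of $h(x)$ and of $H_\theta$. By Theorem \ref{main1}, the first of these has spectrum $[E_-,E_+]$ when $\alpha\in\Omega$.

For almost every $\alpha$ the points $k\alpha$ are dense in $\T^m$. Since $h(x)$ is norm continuous in $x$ and unitarily equivalent to $h(x+k\alpha)$, its spectrum is then independent of $x$. It therefore equals $[E_-,E_+]$. \qed

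\end{document}
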